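\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm,url}

\title[The pseudoloop lemma for smooth digraphs]{The pseudoloop lemma for smooth digraphs\\ and 4-ary pseudo-Siggers polymorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\supp}{supp}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\grp}{\mathcal{G}}
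\newcommand{\clo}{\mathcal{C}}
\newcommand{\Proj}{\mathcal{P}}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tup}[1]{\mathbf{#1}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1}:}

\begin{document}

\begin{abstract}
Barto and Pinsker proved that an $\omega$-categorical core either pp-interprets all finite structures with parameters or has a $6$-ary pseudo-Siggers polymorphism. We show that in the second case it has polymorphisms satisfying the $4$-ary identity $\alpha s(a,r,e,a)\approx\beta s(r,a,r,e)$. More generally, we determine all identities of this shape that characterize the second case; arity four is the least possible. The result follows from a pseudoloop lemma for $\omega$-categorical smooth digraphs of algebraic length~$1$, which confirms a conjecture of Barto and Pinsker.

We also construct an $\omega$-categorical core whose polymorphism clone has a homomorphism to the projections, but no continuous one. This answers a question of Bodirsky, Pinsker and Pongr\'acz, and shows that topology does matter once parameters are disallowed.
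\end{abstract}

\maketitle

\section{Introduction and Main Results}

For a relational structure $\A$ of finite signature, the constraint satisfaction problem $\CSP(\A)$ asks whether a given finite structure has a homomorphism to $\A$. For the triangle $\K_3$ this is graph $3$-coloring. If a core $\A$ pp-interprets $\K_3$ with parameters, then $\CSP(\A)$ is NP-hard. This paper is about the symmetries that $\A$ must have when there is no such interpretation.

Definitions are collected in Section~\ref{sect:notation}, and background can be found in~\cite{Book}. All structures are at most countable, and their signatures may be infinite.

\subsection{CSPs over finite structures}
A finite core that does not pp-interpret $\K_3$ with parameters has a CSP solvable in polynomial time~\cite{Bulatov,Zhuk}. Siggers~\cite{Siggers} characterized these cores by the existence of a polymorphism satisfying $s(x,y,x,z,y,z)\approx s(y,x,z,x,z,y)$. Kearnes, Markovi\'c and McKenzie~\cite{KMM} replaced this identity by
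\[
s(a,r,e,a)\approx s(r,a,r,e).
\]
Both results come from theorems that produce a loop in a graph. The first needs only undirected graphs. The second rests on the theorem of Barto, Kozik and Niven~\cite{BKN} that a finite loopless smooth digraph of algebraic length~$1$ pp-interprets $\K_3$ with parameters.

\subsection{CSPs over infinite structures}
Bodirsky and Pinsker conjectured that the same borderline separates hard from tractable CSPs for reducts of finitely bounded homogeneous structures; see~\cite{BPP}. Such structures have $\omega$-categorical cores, for which the borderline was described by Barto and Pinsker. (The equivalence of the first two items is from~\cite{TopoBirk}.)

\begin{theorem}[{\cite[Theorems 1.5 and 1.6]{BP}}]\label{thm:BP}
For an $\omega$-categorical core $\A$, the following are equivalent.
\begin{itemize}
\item $\A$ does not pp-interpret $\K_3$ with parameters.
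\item No stabilizer of $\Pol(\A)$ has a continuous clone homomorphism to the clone $\Proj$ of projections.
\item No stabilizer of $\Pol(\A)$ has a clone homomorphism to $\Proj$.
\item $\A$ has a $6$-ary pseudo-Siggers polymorphism: there are $s,\alpha,\beta\in\Pol(\A)$ with $\alpha s(x,y,x,z,y,z)\approx\beta s(y,x,z,x,z,y)$.
\end{itemize}
\end{theorem}

Their proof finds a \emph{pseudoloop}, that is, an edge inside an orbit, in undirected graphs containing a triangle. They conjectured a corresponding statement for smooth digraphs of algebraic length~$1$ \cite[Conjecture~5.2]{BP}, and observed that it would lower the arity in Theorem~\ref{thm:BP} to four.

Several cases have been settled since. Barto, Bodor, Kozik, Mottet and Pinsker~\cite{BBKMP} treated smooth digraphs whose quotient by the orbits is symmetric and not bipartite. Brunar, Kozik, Nagy and Pinsker~\cite{BKNP} treated all smooth digraphs of algebraic length~$1$, but with the unions of pairs of orbits added to the structure, and with pp-constructions in place of pp-interpretations. They obtained the $4$-ary identity under a similar conservativity assumption, and recorded the general case as open. Brunar, Pinsker and Sch\"obi~\cite{BPS} obtained it for temporal and phylogeny constraint languages. Not every finite characterization survives: pseudo-weak-near-unanimity polymorphisms need not exist~\cite{BBKMP}.

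\subsection{The results}
A finite digraph with edges $(u_1,v_1),\dots,(u_n,v_n)$, where $n\geq1$, defines the \emph{pseudoloop condition}
\[
\alpha f(u_1,\dots,u_n)\approx\beta f(v_1,\dots,v_n),
\]
in which the vertices serve as variables~\cite{GJP}. The $6$-ary pseudo-Siggers identity is the condition of $\K_3$.

\begin{theorem}\label{thm:main}
For an $\omega$-categorical core $\A$, the following are equivalent.
\begin{itemize}
\item[(i)] $\A$ satisfies the conditions of Theorem~\ref{thm:BP}.
\item[(ii)] $\A$ has a $4$-ary pseudo-Siggers polymorphism: there are $s,\alpha,\beta\in\Pol(\A)$ with
\[
\alpha s(a,r,e,a)\approx\beta s(r,a,r,e).
\]
\item[(iii)] $\Pol(\A)$ satisfies the pseudoloop condition of every finite digraph that has a smooth subdigraph of algebraic length~$1$.
\item[(iv)] There are $o,\alpha,\beta,\gamma\in\Pol(\A)$ with
\[
\alpha o(x,y,y,y,x,x)\approx\beta o(y,x,y,x,y,x)\approx\gamma o(y,y,x,x,x,y).
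\]
\end{itemize}
\end{theorem}

The class of digraphs in (iii) cannot be enlarged, and the arity in (ii) cannot be lowered; see Section~\ref{sect:optimal}. Item (iv) is the pseudo-version of Ol\v{s}\'ak's identities~\cite{Olsak}. Items (ii) and (iii) are derived from the next theorem, which is \cite[Conjecture~5.2]{BP}.

\begin{theorem}[The pseudoloop lemma for digraphs]\label{thm:loop}
Let $(G;R)$ be a smooth digraph of algebraic length~$1$, and let $\grp$ be an oligomorphic group of its automorphisms. If no edge has both ends in the same orbit of $\grp$, then $(G;R)$, expanded by the orbits of $\grp$ on finite tuples, pp-interprets $\K_3$ with parameters.
\end{theorem}

Theorem~\ref{thm:BP} also raises the question whether continuity is still irrelevant when $\Pol(\A)$ is considered instead of its stabilizers. This was asked in~\cite{BPP} and in \cite[Section~6.1]{BP}. Karl and Pinsker~\cite{KP} recently gave a positive answer for reducts of homogeneous Ramsey structures in a finite relational language. In general the answer is negative.

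\begin{theorem}\label{thm:cont}
There is an $\omega$-categorical core $\A$ such that $\Pol(\A)$ has a clone homomorphism to $\Proj$, but no continuous one.
\end{theorem}

\subsection{Outline and proof strategy}
Theorem~\ref{thm:loop} is proved in Section~\ref{sect:loop}, starting from the $6$-ary identity. For identities without the outer unary operations, Ol\v{s}\'ak~\cite{OlsakLoops} derived the $4$-ary Siggers identity from the $6$-ary one by nesting terms. The obstacle in our setting is that a pseudo-identity can be applied only at the root of a term. We get around this by composing two copies of the outer operation, one aligned with each side of the identity (Lemma~\ref{lem:ladder}). The outcome is an arbitrarily long sequence of polymorphisms, each of which has the next one as a minor in two different ways, up to automorphisms.

If there is no pseudoloop, these polymorphisms give proper colorings of the powers of a fixed finite digraph with a bounded number of colors. Lemma~\ref{lem:fixed} rules this out. Its proof turns colorings into Lipschitz functions on tori, adds up phases coming from several layers, extracts short lists of coordinates by Austin's junta theorem~\cite{Austin}, and compares the lists of separated sets of layers by a Ramsey-theoretic and topological argument. We claim no novelty for this scheme. To our knowledge it originates in the recent proof that coloring $3$-colorable graphs with a constant number of colors is NP-hard~\cite{OpenAI}. We use no statement from that paper, and prove the version we need in full. An earlier analytic approach to finite loop lemmas is due to Kun and Szegedy~\cite{KS}.

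Section~\ref{sect:main} contains the proof of Theorem~\ref{thm:main}, Section~\ref{sect:discussion} discusses the scope of both theorems, and Section~\ref{sect:homos} proves Theorem~\ref{thm:cont}. Open problems are listed in Section~\ref{sect:conclusion}.

\section{Definitions and Notation}\label{sect:notation}

\subsection{Cores and interpretations}
A permutation group is \emph{oligomorphic} if it has finitely many orbits on $n$-tuples for each $n$, and $\A$ is \emph{$\omega$-categorical} if $\Aut(\A)$ is oligomorphic. Such an $\A$ is a \emph{core} if every endomorphism agrees on every finite set with some automorphism.

A \emph{pp-formula} is built from atomic formulas by conjunction and existential quantification. A \emph{pp-interpretation} is an interpretation given by pp-formulas; \emph{with parameters}, these may name elements. In an $\omega$-categorical structure, a relation is pp-definable exactly if all polymorphisms preserve it~\cite{BN}. In a core, all orbits of tuples are pp-definable~\cite{Book}.

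\subsection{Clones and minors}
The \emph{polymorphisms} of $\A$ are the homomorphisms from finite powers of $\A$ to $\A$. They form the clone $\Pol(\A)$, which carries the topology of pointwise convergence. A \emph{stabilizer} of $\Pol(\A)$ consists of the polymorphisms $f$ with $f(c,\dots,c)=c$ for all $c$ in a given finite set. A \emph{clone homomorphism} preserves arities, projections and composition, and $\Proj$ is the clone of projections on $\{0,1\}$.

We index arguments by finite nonempty sets, so an operation of \emph{arity $X$} is a map $f\colon A^X\to A$. For $\pi\colon X\to X'$, the \emph{minor} $f^\pi$ has arity $X'$ and is given by $f^\pi(a)=f(a\circ\pi)$. For $g$ of arity $X'$, the operation $f*g$ of arity $X\times X'$ is
\[
(f*g)(a)=f\bigl((g(a(x,\cdot)))_{x\in X}\bigr).
\]
This product is associative. We write $g^{*i}$ for its powers, with $g^{*0}$ the identity map.

For finite $F\subseteq A$ and polymorphisms $f,g$ of arity $X$, write $f\sim_F g$ if $\gamma f$ and $g$ agree on $F^X$ for some $\gamma\in\Aut(\A)$. This equivalence relation is preserved by taking minors. In an $\omega$-categorical core it has finitely many classes in each arity, and $ef\sim_F f$ for every endomorphism $e$.

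\subsection{Digraphs}
A digraph $(G;R)$ is \emph{smooth} if every vertex is the tail of an edge and the head of an edge. A \emph{walk} follows edges forwards, and its length is its number of steps. We write $x\,R^n\,y$ if there is a walk of length $n$ from $x$ to $y$. An \emph{oriented walk} may also follow edges backwards; its \emph{algebraic length} is the number of forward steps minus the number of backward steps. A digraph has \emph{algebraic length~$1$} if some closed oriented walk does. For a sequence $\tup y$, we write $\tup y^-$ for $\tup y$ without its last entry and $\tup y^+$ for $\tup y$ without its first entry.

\subsection{Tools from analysis and topology}
Throughout, $\|\cdot\|$ is the $\ell_1$-norm on $\mathbb R^c$, powers of metric spaces carry the maximum metric, and $\Ex$ is expectation under the uniform measure. The following is \cite[Theorem~1.1]{Austin}, applied to each component.

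\begin{theorem}[Austin]\label{thm:junta}
Let $I$ be a circle or a compact interval. For all $c\geq 1$ and $L,\zeta>0$ there is $K\geq1$ with the following property. If $X$ is finite and $g\colon I^X\to\mathbb R^c$ has $L$-Lipschitz components, then $\Ex\|g-\tilde g\|\leq\zeta$ for some bounded measurable $\tilde g$ that depends on at most $K$ coordinates.
\end{theorem}

\begin{theorem}[Knaster, Kuratowski, Mazurkiewicz~\cite{KKM}]\label{thm:KKM}
Let $\Delta$ be the simplex of probability vectors on a finite set $H$, and let $C_a\subseteq\Delta$ be closed for each $a\in H$. If every $v\in\Delta$ lies in $C_a$ for some $a$ in the support of $v$, then the sets $C_a$ have a common point.
\end{theorem}

\section{The Pseudoloop Lemma}\label{sect:loop}

The proof of Theorem~\ref{thm:loop} uses two lemmas, which we state now and prove afterwards.

\begin{definition}
A \emph{ladder} of height $N$ consists of finite nonempty sets $X_0,\dots,X_N$ and maps $\pi_i^0,\pi_i^1\colon X_i\to X_{i+1}$ for $0\leq i<N$ such that, for every $i<N$ and $x\in X_i$, the elements
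\[
\pi_{N-1}^{\eps_{N-1}}\circ\dots\circ\pi_i^{\eps_i}(x),\qquad(\eps_i,\dots,\eps_{N-1})\in\{0,1\}^{N-i},
\]
are pairwise distinct.
\end{definition}

\begin{lemma}\label{lem:ladder}
For every $N$ there is a ladder of height $N$ with the following property. Whenever $\A$ is an $\omega$-categorical core with a $6$-ary pseudo-Siggers polymorphism and $F\subseteq A$ is finite, there are $f_i\in\Pol(\A)$ of arity $X_i$ such that
\[
f_i^{\pi_i^\eps}\sim_F f_{i+1}\qquad\text{for all } i<N \text{ and } \eps\in\{0,1\}.
\]
\end{lemma}

It will matter that the ladder does not depend on $F$.

\begin{definition}
For $k\geq1$ and $p\geq2$, the \emph{crown} $Y=Y(k,p)$ is the set $\Z_{2kp}$ with the partial order in which each even $y$ lies below $y-1$ and $y+1$, and there are no other strict relations. We let $\nu$ be its automorphism $y\mapsto y+2k$. On powers of $Y$, the order and $\nu$ are defined componentwise.
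\end{definition}

\begin{lemma}\label{lem:fixed}
For every crown $Y$ and every finite nonempty set $Q$ there is $N$ with the following property. Suppose that we are given a ladder of height $N$ and maps $\Phi_i$ from $Y^{X_i}$ to the power set of $Q$, for $0\leq i\leq N$, such that
\begin{itemize}
\item[(a)] $\Phi_i(y)\supseteq\Phi_i(y')$ whenever $y\leq y'$, and
\item[(b)] $\Phi_{i+1}(y)\subseteq\Phi_i(y\circ\pi_i^\eps)$ for all $i<N$, $y\in Y^{X_{i+1}}$ and $\eps\in\{0,1\}$.
\end{itemize}
Then $\Phi_i(y)=\Phi_i(\nu y)$ for some $i$ and some $y\in Y^{X_i}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
Suppose that there is no pseudoloop, and that the expansion $\A$ of $(G;R)$ by the orbits does not pp-interpret $\K_3$ with parameters.

\step{0} An endomorphism of $\A$ preserves all orbits, so it agrees on every finite set with an element of $\grp$. Thus $\A$ is an $\omega$-categorical core, and $\Aut(\A)$ has the same orbits as $\grp$. By Theorem~\ref{thm:BP}, $\A$ has a $6$-ary pseudo-Siggers polymorphism.

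\step{1} The digraph may be acyclic, so we first find sequences that take the place of cycles. Traversing a closed oriented walk of algebraic length~$1$ in reverse, we get vertices $v_0,\dots,v_k=v_0$ and integers $h_0=1,h_1,\dots,h_k=0$ such that for each $i<k$, either $v_i\,R\,v_{i+1}$ and $h_{i+1}=h_i+1$, or $v_{i+1}\,R\,v_i$ and $h_{i+1}=h_i-1$. Note that $|h_i|\leq k$. The powers of $R$ are $\grp$-invariant, so they form a finite semigroup. Hence there is $p>k$ with $R^{2p}=R^p$.

Using smoothness, choose $x_0,\dots,x_{2k-1}$ such that
\begin{align*}
&v_i\,R^{p-h_i}\,x_{2i-1}&&(1\leq i\leq k),\\
&x_{2i}\,R^{p+h_i}\,v_i\quad\text{and}\quad x_{2i}\,R^{p+h_{i+1}}\,v_{i+1}&&(0\leq i<k).
\end{align*}
For the second line, walk backwards from the tail of the edge between $v_i$ and $v_{i+1}$. It follows that $x_i\,R^{2p}\,x_j$ when $i$ is even and $|i-j|=1$, and that $x_0\,R^{2p+1}\,x_{2k-1}$.

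Next choose vertices $a^i_m$ for $0\leq i<2k$ and $m\in\mathbb N$. For odd $i$, use smoothness to get $x_i\,R^p\,a^i_0\,R^p\,a^i_1\,R^p\cdots$. For even $i$, start with $a^i_0\,R^p\,x_i$, and use $R^p=R^{2p}$ to choose $a^i_{m+1}$ with $a^i_m\,R^p\,a^i_{m+1}\,R^p\,x_i$.

For $0\leq i,j<2k$, call a triple $(i,j,\ell)$ a \emph{transition} if $\ell=p$ and $i=j$, or if $\ell=p$, $i$ is even and $|i-j|=1$, or if $(i,j,\ell)=(0,2k-1,p+1)$. Since $R^{2p}=R^p$, we have
\begin{equation}\label{eq:transition}
a^i_m\,R^\ell\,a^j_{m'}\qquad\text{for every transition $(i,j,\ell)$ and all $m<m'$.}
\end{equation}
Fix a witnessing walk for each $(i,j,\ell,m,m')$.

\step{2} Let $Y=Y(k,p)$, and let $\Y$ be the digraph on $Y$ with an edge from $y$ to $y'$ exactly if $\nu y\leq y'$. Put $n=2p+2$. For each walk $\tup y=(y_0,\dots,y_n)$ in $\Y$ and each strictly increasing $\tup m=(m_0,\dots,m_n)$ in $\mathbb N$, we define a vertex $\psi(\tup y,\tup m)\in G$ in such a way that
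\begin{equation}\label{eq:psi}
\psi(\tup y^-,\tup m^-)\;R\;\psi(\tup y^+,\tup m^+)
\end{equation}
whenever $\tup y$ is a walk and $\tup m$ is strictly increasing, both with $n+2$ entries.

Divide $Y$ into the $p$ \emph{blocks} $\{2kj,\dots,2kj+2k-1\}$, $j\in\Z_p$. Each step of a walk in $\Y$ adds $2k$, with at most one exception, in which $2k\pm1$ is added to an even element. (After the exception all entries are odd.) Every step moves to the next block, except a step that adds $2k-1$ to a multiple of $2k$, which stays in its block. Call a time $\tau\geq1$ \emph{marked} if $y_\tau$ lies in the block $\{0,\dots,2k-1\}$ and $y_{\tau-1}$ does not. Then any $p+1$ consecutive positive times include a marked one. Moreover, if $\sigma<\sigma'$ are consecutive marked times, then $(y_\sigma,y_{\sigma'},\sigma'-\sigma)$ is a transition.

Given $\tup y$ and $\tup m$ with $n+1$ entries, take the consecutive marked times with $\sigma\leq p+1<\sigma'$. Let $\psi(\tup y,\tup m)$ be the vertex reached after $p+1-\sigma$ steps on the walk of length $\sigma'-\sigma$ from $a^{y_\sigma}_{m_\sigma}$ to $a^{y_{\sigma'}}_{m_{\sigma'}}$ that was fixed for~\eqref{eq:transition}. Shifting both sequences by one position advances this vertex by one step along that walk. If it arrives at the end, it is the first vertex of the next such walk. This proves~\eqref{eq:psi}.

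\step{3} Let $Q_0$ be the set of orbits of $\grp$ on $G$, ordered by equality. Let $Q_{j+1}$ be the set of downward closed subsets of $Q_j$, ordered by inclusion. Take $N$ from Lemma~\ref{lem:fixed} for $Y$ and $Q=Q_n$, and take the ladder of height $N$ from Lemma~\ref{lem:ladder}. We construct maps $\kappa_i$ from the walks of length $n$ in $\Y^{X_i}$ to $Q_0$ such that
\begin{align}
\kappa_i(\tup y^-)&\not\leq\kappa_i(\tup y^+),\label{eq:proper}\\
\kappa_{i+1}(\tup y)&\leq\kappa_i(\tup y\circ\pi_i^\eps)\label{eq:lax}
\end{align}
for all walks $\tup y$ for which these expressions are defined. Here $\pi_i^\eps$ is composed with each entry of $\tup y$.

Let $M$ be a large integer, and let $F$ be the finite set of values $\psi(\tup y,\tup m)$ in which all entries of $\tup m$ are below $M$. Take $f_0,\dots,f_N$ from Lemma~\ref{lem:ladder}. A walk $\tup y$ in $\Y^{X_i}$ is a family of walks $\tup y(x)$ in $\Y$, indexed by $x\in X_i$. For each $\tup m$ as above, put
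\[
\kappa_i^{\tup m}(\tup y)=\text{the orbit of }f_i\bigl((\psi(\tup y(x),\tup m))_{x\in X_i}\bigr).
\]
The number of possibilities for the family $(\kappa^{\tup m}_0,\dots,\kappa^{\tup m}_N)$ is bounded independently of $M$. So if $M$ was chosen large enough, Ramsey's theorem gives a strictly increasing $\tup m$ with $n+2$ entries such that $\kappa_i^{\tup m^-}=\kappa_i^{\tup m^+}$ for all $i$. Call this common map $\kappa_i$. Since $f_i$ preserves $R$ and there is no pseudoloop, \eqref{eq:psi} gives~\eqref{eq:proper}. The choice of the $f_i$ gives~\eqref{eq:lax}, with equality.

\step{4} We extend $\kappa_i$ to shorter walks, using the classical passage from colorings of edges to colorings of vertices (cf.~\cite{PR}). By downward recursion on $j<n$, define for a walk $\tup y$ of length $j$
\[
\kappa_i(\tup y)={\downarrow}\{\kappa_i(\tup z):\tup z\text{ is a walk with }\tup z^-=\tup y\}\in Q_{n-j},
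\]
where ${\downarrow}$ denotes downward closure. Both \eqref{eq:proper} and \eqref{eq:lax} pass to shorter walks. For \eqref{eq:proper}, suppose that $\kappa_i(\tup y^-)\subseteq\kappa_i(\tup y^+)$. Then $\kappa_i(\tup y)\in\kappa_i(\tup y^+)$, so $\kappa_i(\tup y)\leq\kappa_i(\tup z)$ for some walk $\tup z$ with $\tup z^-=\tup y^+$. This violates \eqref{eq:proper} for the walk $\tup y$ extended by the last entry of $\tup z$. For \eqref{eq:lax}, note that if $\tup z$ extends $\tup y$, then $\tup z\circ\pi_i^\eps$ extends $\tup y\circ\pi_i^\eps$.

Now $\kappa_i(y)\in Q_n$ is defined for each $y\in Y^{X_i}$, viewed as a walk of length~$0$. Put
\[
\Phi_i(y)={\downarrow}\{\kappa_i(y'):y'\geq y\}\subseteq Q_n.
\]
Condition (a) of Lemma~\ref{lem:fixed} is clear, and (b) follows from~\eqref{eq:lax}. Hence $\Phi_i(y)=\Phi_i(\nu y)$ for some $i$ and $y$. In particular, $\kappa_i(y)\leq\kappa_i(y')$ for some $y'\geq\nu y$. As $(y,y')$ is a walk, this contradicts~\eqref{eq:proper}.
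\end{proof}

We turn to the two lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:ladder}]
Let $V=\{1,2,3\}$, and let $E$ be the set of the six pairs $e=(e_0,e_1)\in V^2$ with $e_0\neq e_1$. Let $Z_0$ be a singleton, let $Z_{j+1}=Z_j\times Z_j\times E$, and define
\[
\mu^\eps\colon Z_{j+1}\to Z_j\times V,\qquad(z_1,z_0,e)\mapsto(z_\eps,e_\eps).
\]
Put $X_i=Z_{N-i}\times V^i$ and $\pi_i^\eps=\mu^\eps\times\mathrm{id}_{V^i}$. Suppose that we apply two different sequences of these maps to the same element. At the first place where they differ, they produce the two distinct letters $e_0,e_1\in V$ of one pair $e$, and later maps leave these letters in place. So we have a ladder.

View the pseudo-Siggers polymorphism $s$ as having arity $E$, and let $s_\eps$ be its minor under $e\mapsto e_\eps$. Then $\alpha s_0=\beta s_1$ for some endomorphisms $\alpha,\beta$. Let $F'$ be the finite set of values that $s_0^{*0},\dots,s_0^{*N}$ take on arguments from $F$.

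We define $g_j\in\Pol(\A)$ of arity $Z_j$, starting with the identity map $g_0$. Given $g_j$, let $d(x)=g_j(x,\dots,x)$. Since $\A$ is a core, $ds_1\sim_{F'}\beta s_1=\alpha s_0\sim_{F'}s_0$. Choose an automorphism $\gamma$ such that $\gamma ds_1$ and $s_0$ agree on $(F')^V$, and put
\[
g_{j+1}=g_j*(\gamma g_j)*s.
\]
Taking the minor under $\mu^1$ identifies all arguments of the inner copy of $g_j$, and $\mu^0$ does the same for the outer copy. Therefore
\[
g_{j+1}^{\mu^1}=g_j*(\gamma ds_1)\qquad\text{and}\qquad g_{j+1}^{\mu^0}=d\gamma(g_j*s_0).
\]
Both operations are $\sim_{F'}$-equivalent to $g_j*s_0$. By the choice of $F'$, the operations $f_i=g_{N-i}*s_0^{*i}$ are as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fixed}]
Let $Y=Y(k,p)$, $q=2kp$ and $c=|Q|$. We regard $Y$ as a subset of the circle $T=\mathbb R/q\Z$.

\step{0} We begin with two estimates. For bounded measurable $\Gamma\colon T^X\to\mathbb R^Q$ and $x\in X$, let
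\[
\Inf_x(\Gamma)=\Ex\|\Gamma(\varphi)-\Gamma(\varphi')\|,
\]
where $\varphi$ is uniform and $\varphi'$ arises from $\varphi$ by resampling the coordinate $x$. By the triangle inequality,
\begin{equation}\label{eq:infcont}
|\Inf_x(\Gamma)-\Inf_x(\Gamma')|\leq2\,\Ex\|\Gamma-\Gamma'\|.
\end{equation}
Call $\Gamma$ \emph{good} if its components are $1$-Lipschitz and $\|\Gamma(\varphi)-\Gamma(\varphi+2k)\|\geq1$ for all $\varphi$, where $2k$ is added to every coordinate. We claim that there is $\delta>0$, depending only on $q$ and $c$, such that every good $\Gamma$ satisfies
\begin{equation}\label{eq:inf}
\sum_{x\in X}\Inf_x(\Gamma)\leq cq\qquad\text{and}\qquad\max_{x\in X}\Inf_x(\Gamma)\geq\delta.
\end{equation}
Each component $g$ of $\Gamma$ is differentiable almost everywhere, with $\sum_x|\partial_xg|\leq1$. Its oscillation along a circle in direction $x$ is at most the integral of $|\partial_xg|$ over that circle. So $g$ contributes at most $q\,\Ex|\partial_xg|$ to $\Inf_x(\Gamma)$, which proves the first inequality.

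For the second, let $\varphi,\varphi''$ be independent and uniform. Comparing both $\Gamma(\varphi)$ and $\Gamma(\varphi+2k)$ with $\Gamma(\varphi'')$ gives $\Ex\|\Gamma(\varphi)-\Gamma(\varphi'')\|\geq1/2$. By Theorem~\ref{thm:junta}, $\Gamma$ is within $1/8$ of a function depending on a set $J$ of at most $K_0=K_0(q,c)$ coordinates. Resampling all coordinates outside $J$ thus changes $\Gamma$ by at most $1/4$ in expectation. Resampling those in $J$ one at a time, we get $\sum_{x\in J}\Inf_x(\Gamma)\geq1/4$. So $\delta=1/(4K_0)$ works.

\step{1} We fix the following constants, in this order:
\begin{itemize}
\item integers $B>cq/\delta$ and $n\geq4cqB/\delta$, and $M=(2n+1)^B$;
\item the bound $K_1$ of Theorem~\ref{thm:junta} for $I=[0,q]$, $L=B$ and $\zeta=\delta/(8M)$, and $K=MK_1$;
\item an integer $r$ large enough for the use of Ramsey's theorem in Step~4, which depends only on $B$ and $K$;
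\item an integer $b$ with $2^b>4^rK^2$, and $N=br$.
\end{itemize}
Suppose that a ladder of height $N$ and maps $\Phi_i$ satisfy (a) and (b), but that $\Phi_i(y)\neq\Phi_i(\nu y)$ for all $i$ and $y$. For $1\leq l\leq r$, put $W_l=X_{bl}$ and $\Psi_l=\Phi_{bl}$. A choice of $\eps_0,\dots,\eps_{N-1}\in\{0,1\}$, which we make in Step~3, determines maps $\rho_{lm}\colon W_l\to W_m$ for $l\leq m$ by composing the $\pi_i^{\eps_i}$. By (b),
\begin{equation}\label{eq:layers}
\Psi_m(y)\subseteq\Psi_l(y\circ\rho_{lm}).
\end{equation}

\step{2} For any such choice, we construct a continuous family of good functions on $T^{W_r}$. For $z\in T$ and $0<u<1$, let $[z]_u$ be the odd element of $Y$ at distance less than $u$ from $z$ if there is one, and otherwise the even element nearest to $z$. Then $[z+2k]_u=\nu[z]_u$, and
\begin{equation}\label{eq:round}
[z]_u\leq[z']_{u'}\qquad\text{if }\operatorname{dist}(z,z')\leq\eta\text{ and }u+\eta\leq u'<1.
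\end{equation}
Indeed, if $[z]_u$ is odd, then its distance from $z'$ is less than $u'$. If it is even, then its distance from $z'$ is at most $1-u+\eta<1+u'$, so $[z']_{u'}$ is $[z]_u$ or one of its two neighbors. We apply $[\,\cdot\,]_u$ to tuples componentwise.

A \emph{weight} is a vector $t\in[0,2]^r$ with maximum $2$ whose support $\supp t$ has at most $B$ elements. Let $t$ be a weight, let $\theta=(\theta_1,\dots,\theta_r)$ with $\theta_m\in[0,q]^{W_m}$, and let $\varphi\in T^{W_r}$. For $1\leq l\leq r$ and $0<u<1$, put
\begin{gather*}
z_l=\varphi\circ\rho_{lr}+\sum_{m\geq l}\max(t_m-1,0)\,(\theta_m\circ\rho_{lm})\in T^{W_l},\\
l(u)=\min\{l:t_l>u\},\qquad P(u)=\Psi_{l(u)}\bigl([z_{l(u)}]_u\bigr)\subseteq Q.
\end{gather*}
Let $\Gamma_{t,\theta}(\varphi)\in\mathbb R^Q$ be the vector whose entry at $\gamma\in Q$ is the length of the set $\{u:\gamma\in P(u)\}$. We will see in a moment that this set is an interval.

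Consider a second triple $(t',\theta',\varphi')$, and mark the associated objects by primes. Suppose that $|t_l-t'_l|\leq\eta$ and $\operatorname{dist}(z_l,z'_l)\leq\eta$ for all $l$. We claim that
\begin{equation}\label{eq:shift}
P'(u')\subseteq P(u)\qquad\text{whenever }u>0\text{ and }u+\eta\leq u'<1.
\end{equation}
Let $l=l(u)$ and $m=l'(u')$. From $t_m\geq t'_m-\eta>u$ we get $l\leq m$. Since $t'_j\leq u'<1$ for all $j<m$, we have $z'_l=z'_m\circ\rho_{lm}$. Now \eqref{eq:layers}, \eqref{eq:round} and (a) give
\[
P'(u')=\Psi_m([z'_m]_{u'})\subseteq\Psi_l([z'_l]_{u'})\subseteq\Psi_l([z_l]_u)=P(u).
\]

For equal triples and $\eta=0$, \eqref{eq:shift} shows that each set $\{u:\gamma\in P(u)\}$ is an initial segment of $(0,1)$. In general it shows, by symmetry, that corresponding entries of $\Gamma_{t,\theta}(\varphi)$ and $\Gamma_{t',\theta'}(\varphi')$ differ by at most $\eta$. Hence each entry is $1$-Lipschitz in $\varphi$ and $B$-Lipschitz in $\theta$. It is $qB$-Lipschitz in $t$ as long as $\supp t$ stays within a fixed set of size $B$.

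Replacing $\varphi$ by $\varphi+2k$ replaces $[z_{l(u)}]_u$ by its image under $\nu$, and so changes every $P(u)$ to a different set $P'(u)$. Because we are measuring initial segments,
\[
\|\Gamma_{t,\theta}(\varphi)-\Gamma_{t,\theta}(\varphi+2k)\|=\int_0^1|P(u)\mathbin{\triangle}P'(u)|\,du\geq1.
\]
Thus every $\Gamma_{t,\theta}$ is good.

\step{3} We attach a short list of elements of $W_r$ to each possible support. A \emph{grid weight} is a weight whose entries are multiples of $1/n$. At most $M$ grid weights have their support within a given set of size at most $B$.

Let $t$ be a grid weight with support $S$. The function $g_t(\theta)=\Gamma_{t,\theta}(0)$ depends only on the $\theta_m$ with $m\in S$. Since $l(u)\in S$ for all $u$, it involves the maps $\rho_{lm}$ only for $l,m\in S$. By Theorem~\ref{thm:junta}, there is a function $\tilde g_t$ with
\begin{equation}\label{eq:approx}
\Ex\|g_t-\tilde g_t\|\leq\frac{\delta}{8M}
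\end{equation}
that depends on at most $K_1$ coordinates $\theta_m(x)$, where $m\in S$ and $x\in W_m$. We choose $\tilde g_t$ by a fixed rule from $t$ and $g_t$. For nonempty $S\subseteq\{1,\dots,r\}$ with $|S|\leq B$, let $J(S)\subseteq W_r$ consist of the elements $\rho_{mr}(x)$ for all these coordinates and all grid weights with support $S$. Then $|J(S)|\leq K$.

We claim that $\eps_0,\dots,\eps_{N-1}$ can be chosen so that
\begin{equation}\label{eq:separated}
J(S)\cap J(S')=\emptyset\qquad\text{whenever }\max S<\min S'.
\end{equation}
Choose them independently and uniformly. Fix such $S$ and $S'$, let $m=\max S$, and condition on all $\eps_i$ except those with $bm\leq i<b(m+1)$. This determines $J(S')$. It also determines a set of at most $K$ elements of $W_m$ whose image under $\rho_{mr}$ is $J(S)$. By the definition of a ladder, the $2^b$ remaining choices send each of these elements to $2^b$ distinct points. So $J(S)$ meets $J(S')$ with probability at most $K^22^{-b}$. There are at most $4^r$ pairs $(S,S')$, and the claim follows from the choice of $b$. Fix such $\eps_0,\dots,\eps_{N-1}$.

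\step{4} We find a set $H\subseteq\{1,\dots,r\}$ of size $B$ and a map $h\colon W_r\to H$ such that
\begin{equation}\label{eq:attach}
h(x)\in S\qquad\text{whenever }\emptyset\neq S\subseteq H\text{ and }x\in J(S).
\end{equation}
Enumerate each $J(S)$ as $j(S,1),j(S,2),\dots$. Color each $U\subseteq\{1,\dots,r\}$ of size at most $2B$ by the set of all $(S,i,S',i')$ such that $S,S'\subseteq U$ and the elements $j(S,i)$ and $j(S',i')$ are defined and equal. Here $U$ is identified with $\{1,\dots,|U|\}$ in increasing order, so the number of colors is bounded in terms of $B$ and $K$. By Ramsey's theorem and the choice of $r$, there is a set $H'$ of size $2B$ whose subsets of equal size have equal colors. For $S,S'\subseteq H'$, whether $j(S,i)$ and $j(S',i')$ are defined and equal then depends only on $i$, $i'$ and the order pattern of the pair $(S,S')$.

Let $H$ consist of the first, third, fifth, \dots\ elements of $H'$. Suppose that no value $h(x)$ satisfies \eqref{eq:attach} for some $x$. Then for every $a\in H$ there is $S_a\subseteq H\setminus\{a\}$ with $x\in J(S_a)$. Write $x=j(S,i)$ for some $S\subseteq H$. For $a\in S$, let $S^a$ arise from $S$ by replacing $a$ with its successor in $H'$. The pairs $(S,S_a)$ and $(S^a,S_a)$ have the same pattern, so $j(S^a,i)=x=j(S,i)$.

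Take any two subsets of $H'$ of size $|S|$ whose increasing enumerations differ in exactly one place. In a suitable order they have the pattern of some $(S,S^a)$, so $j(\cdot,i)$ agrees on them. Such changes connect all subsets of $H'$ of size $|S|$. Hence $x$ lies in the list of the first $|S|$ elements of $H'$ and in the list of the last $|S|$ elements. This contradicts~\eqref{eq:separated}.

\step{5} We now choose $\theta$. Let $t$ be a grid weight with support in $H$, and fix $m$ with $t_m=2$. For $\varphi\in T^{W_r}$, let $\theta^\varphi$ arise from $\theta$ by adding $\varphi\circ\rho_{mr}$ to $\theta_m$ modulo $q$. Since $l(u)\leq m$ for all $u$, and $\theta_m$ has coefficient $1$ in $z_{l(u)}$,
\[
\Gamma_{t,\theta}(\varphi)=g_t(\theta^\varphi).
\]
For each $\varphi$, the map $\theta\mapsto\theta^\varphi$ preserves the uniform measure. So by \eqref{eq:approx}, the mean of $\|\Gamma_{t,\theta}(\varphi)-\tilde g_t(\theta^\varphi)\|$ over $\theta$ and $\varphi$ is at most $\delta/(8M)$. Summing over the at most $M$ grid weights with support in $H$, we find one $\theta$ for which the mean over $\varphi$ is at most $\delta/8$ for all of them. Fix this $\theta$. The function $\varphi\mapsto\tilde g_t(\theta^\varphi)$ depends only on coordinates in $J(\supp t)$. By \eqref{eq:infcont}, every grid weight $t$ with support in $H$ therefore satisfies
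\begin{equation}\label{eq:small}
\Inf_x(\Gamma_{t,\theta})\leq\delta/4\qquad\text{for all }x\notin J(\supp t).
\end{equation}

\step{6} Let $\Delta$ be the simplex of probability vectors on $H$. For $v\in\Delta$, let $t(v)$ be the weight $2v/\max v$, extended by zeros outside $H$. For $a\in H$, put
\[
C_a=\{v\in\Delta:\Inf_x(\Gamma_{t(v),\theta})\geq\delta\text{ for some }x\in W_r\text{ with }h(x)=a\}.
\]
These sets are closed by Step~2 and~\eqref{eq:infcont}. Given $v\in\Delta$, use \eqref{eq:inf} to choose $x$ with $\Inf_x(\Gamma_{t(v),\theta})\geq\delta$. Rounding the entries of $t(v)$ down to multiples of $1/n$ gives a grid weight $t'$ with $\supp t'\subseteq\supp v$. By Step~2 and~\eqref{eq:infcont},
\[
\Inf_x(\Gamma_{t',\theta})\geq\delta-2cqB/n\geq\delta/2.
\]
Then $x\in J(\supp t')$ by \eqref{eq:small}, and so $h(x)\in\supp v$ by~\eqref{eq:attach}. As $v\in C_{h(x)}$, the hypothesis of Theorem~\ref{thm:KKM} holds.

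Let $v$ belong to all the $C_a$. Then $B$ distinct elements $x$ satisfy $\Inf_x(\Gamma_{t(v),\theta})\geq\delta$. Since $B\delta>cq$, this contradicts~\eqref{eq:inf}.
\end{proof}

\section{The main result}\label{sect:main}

We pass from pseudoloops to identities as in \cite[Section~4]{BP}. The next lemma is \cite[Lemma~4.2]{BP} for identities of a more general shape, with the same proof.

\begin{lemma}\label{lem:global}
Let $\A$ be $\omega$-categorical, and let $\sigma_1,\dots,\sigma_m\colon X\to V$ be maps between finite nonempty sets. Suppose that for each finite $F\subseteq A$, some $f\in\Pol(\A)$ satisfies $f^{\sigma_1}\sim_F\dots\sim_Ff^{\sigma_m}$. Then $\alpha_1f^{\sigma_1}=\dots=\alpha_mf^{\sigma_m}$ for some $f\in\Pol(\A)$ and some endomorphisms $\alpha_1,\dots,\alpha_m$.
\end{lemma}

\begin{proof}
By oligomorphicity and K\H{o}nig's lemma, every sequence of maps from a countable set to $A$ has a subsequence that converges after its members are composed with suitable automorphisms. Apply this to witnesses for finite sets $F_1\subseteq F_2\subseteq\cdots$ with union $A$. The limit is a polymorphism $f$ that is a witness for every $F_n$.

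Choose automorphisms $\gamma_{n,i}$ such that $\gamma_{n,1}f^{\sigma_1},\dots,\gamma_{n,m}f^{\sigma_m}$ agree on $F_n^V$. Apply the same fact to the maps $(i,a)\mapsto\gamma_{n,i}(a)$. The limit has the form $(i,a)\mapsto\alpha_i(a)$ for endomorphisms $\alpha_i$, and these are as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i)$\Rightarrow$(iii). Extra edges can be accommodated by dummy arguments, so we may assume that the finite digraph $(V;E)$ is itself smooth and of algebraic length~$1$. Let $\sigma_0,\sigma_1\colon E\to V$ send an edge to its tail and its head. Fix a finite nonempty $F\subseteq A$, and view the restriction $g|_F$ of an operation of arity $V$ as a tuple indexed by $F^V$. Put
\begin{align*}
G&=\{g|_F:g\in\Pol(\A)\text{ of arity }V\},\\
R&=\{(f^{\sigma_0}|_F,f^{\sigma_1}|_F):f\in\Pol(\A)\text{ of arity }E\}.
\end{align*}
The digraph $(G;R)$ is smooth because $\sigma_0$ and $\sigma_1$ are onto. It has algebraic length~$1$ because the projections form a homomorphic image of $(V;E)$ in it. The group $\Aut(\A)$ acts on it oligomorphically and by automorphisms.

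The relations $G$ and $R$ are preserved by $\Pol(\A)$, so they are pp-definable in $\A$. So are the orbits, since $\A$ is a core. By (i), the expansion of $(G;R)$ by the orbits therefore does not pp-interpret $\K_3$ with parameters. Theorem~\ref{thm:loop} yields a pseudoloop, that is, an $f$ with $f^{\sigma_0}\sim_Ff^{\sigma_1}$. Now apply Lemma~\ref{lem:global}.

(iii)$\Rightarrow$(ii). The edges $(a,r),(r,a),(e,r),(a,e)$ form a strongly connected digraph with cycles of lengths $2$ and $3$. It is smooth and has algebraic length~$1$.

(i)$\Rightarrow$(iv). Let $O$ be the set of the six nonconstant triples over $\{0,1\}$, with coordinate maps $\sigma_j\colon O\to\{0,1\}$ for $j\in\Z_3$. Fix a finite $F\subseteq A$. By Lemma~\ref{lem:global}, it suffices to find a polymorphism $o$ of arity $O$ whose three minors $o^{\sigma_j}$ are $\sim_F$-equivalent.

We use the crown $Y=Y(2,3)$. To its elements $1,3,5,7,9,11$ assign the singletons of
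\[
100,\quad110,\quad010,\quad011,\quad001,\quad101,
\]
and to each even element the union of the sets of its two neighbors. The set assigned to $y$ is a product $U_0(y)\times U_1(y)\times U_2(y)\subseteq O$, and $U_{j+1}(\nu y)=U_j(y)$.

Let $C$ be the set of $\sim_F$-classes of polymorphisms of arity $\{0,1\}$. Take $N$ from Lemma~\ref{lem:fixed} for $Y$ and $Q=\Z_3\times C$, and take a ladder and operations $f_i$ from Lemma~\ref{lem:ladder}. For $y\in Y^{X_i}$, put
\[
\Phi_i(y)=\Bigl\{(j,\text{the class of }f_i^w):j\in\Z_3,\ w\in\prod_{x\in X_i}U_j(y(x))\Bigr\}.
\]
Condition (a) holds because $y\leq y'$ implies $U_j(y)\supseteq U_j(y')$, and (b) holds by the choice of the $f_i$. So $\Phi_i(y)=\Phi_i(\nu y)$ for some $i$ and $y$. This means that the same classes occur in $\Phi_i(y)$ for all three values of $j$. Choose $w_j\in\prod_xU_j(y(x))$ with $f_i^{w_0}\sim_Ff_i^{w_1}\sim_Ff_i^{w_2}$. Then $w=(w_0,w_1,w_2)$ maps $X_i$ to $O$, and $o=f_i^w$ is as required.

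(ii)$\Rightarrow$(i) and (iv)$\Rightarrow$(i). We argue as in~\cite{BP}. In both cases we have identities $\alpha_1f^{\sigma_1}=\dots=\alpha_mf^{\sigma_m}$ that projections cannot satisfy. Given a finite set of constants, choose automorphisms $\gamma,\gamma'$ with $\gamma(c)=f(c,\dots,c)$ and $\gamma'(c)=\alpha_1f(c,\dots,c)$ for each constant $c$. The operations $\gamma^{-1}f$ and $(\gamma')^{-1}\alpha_i\gamma$ lie in the stabilizer and satisfy the same identities. Hence the stabilizer has no clone homomorphism to $\Proj$.
\end{proof}

\section{Discussion}\label{sect:discussion}

\subsection{Discussion of the pseudoloop lemma}
Barto and Pinsker also proposed a stronger statement, in which only the quotient of $(G;R)$ by the orbits is assumed to be smooth and of algebraic length~$1$ \cite[Conjecture~5.4]{BP}. It holds for finite digraphs and for symmetric quotients~\cite{BBKMP}. We do not prove it in general, but Theorem~\ref{thm:loop} gives it for a large class of groups.

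\begin{corollary}\label{cor:quotient}
Suppose that no open subgroup of $\grp$ has a proper open subgroup of finite index. Then in Theorem~\ref{thm:loop} it suffices that the quotient of $(G;R)$ by the orbits be smooth and of algebraic length~$1$.
\end{corollary}

\begin{proof}
Oriented walks in the quotient can be lifted from any vertex of the initial orbit. So $(G;R)$ is smooth, and there is an oriented walk of algebraic length~$1$ from some $x$ to $\alpha(x)$ with $\alpha\in\grp$. Let $C$ be the weakly connected component of $x$. The algebraic lengths of closed oriented walks in $C$ form a group $d\Z$, and $d\geq1$ because $R^p=R^{2p}$ for some $p\geq1$.

There is a map $C\to\Z_d$ that increases by $1$ along each edge, unique up to an additive constant. Hence the setwise stabilizer of $C$ acts on $\Z_d$ by translations. The kernel of this action contains the stabilizer of $x$, so it is open. By hypothesis the action is trivial. Since $\alpha$ acts by adding $1$, we get $d=1$.
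\end{proof}

The hypothesis holds for extremely amenable groups, because their open subgroups are again extremely amenable~\cite{BPT}. In particular, it holds for automorphism groups of ordered homogeneous Ramsey structures.

\subsection{Discussion of the pseudo-Siggers theorem}\label{sect:optimal}
Item (iii) of Theorem~\ref{thm:main} is best possible, already for finite structures.

\begin{proposition}\label{prop:optimal}
If a finite digraph $\D$ has no smooth subdigraph of algebraic length~$1$, then its pseudoloop condition fails in some finite core that satisfies the conditions of Theorem~\ref{thm:BP}.
\end{proposition}

\begin{proof}
Let $\D'$ be the union of all smooth subdigraphs of $\D$. In each component of $\D'$, the algebraic lengths of closed oriented walks form a group $d\Z$ with $d\geq2$. So $\D'$ has a homomorphism to a nonempty finite disjoint union $Z$ of directed cycles of length at least $2$.

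On $Z\cup\{\infty\}$, let $m(x,y,z)$ be $\infty$ if some argument is $\infty$. Otherwise let it be $y$ if $y=z$, and $x$ if $y\neq z$. Let $\A$ carry all relations preserved by $m$, so that $\Pol(\A)$ is generated by $m$. As $m$ is idempotent, the identity map is the only endomorphism. As $m(x,x,y)=m(x,y,x)=m(y,x,x)$, no stabilizer has a clone homomorphism to $\Proj$.

Suppose that a term operation $f$ satisfies the condition of $\D$, and let $E'$ be the set of edges whose arguments occur in the term. Assigning $\infty$ to one vertex at a time shows that the tails and the heads of $E'$ form the same set. So $E'$ is contained in $\D'$. Since $m$ preserves the edge relation of $Z$, applying $f$ to the images of these edges gives a loop in $Z$, a contradiction.
\end{proof}

The condition of a digraph with a loop is satisfied by projections. The condition of a loopless digraph implies (i), by the last paragraph of the proof of Theorem~\ref{thm:main}. We obtain a complete classification.

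\begin{corollary}
The pseudoloop condition of a finite digraph $\D$ is equivalent to the conditions of Theorem~\ref{thm:BP} for all $\omega$-categorical cores if and only if $\D$ is loopless and has a smooth subdigraph of algebraic length~$1$.
\end{corollary}

A nonempty loopless smooth digraph with at most three edges is a directed cycle. So no such condition has arity below four.

\section{Mappings to the projection clone}\label{sect:homos}

The construction for Theorem~\ref{thm:cont} combines two known devices. The first is Willard's example \cite[Example~6.3]{BP}, in which polymorphisms act as projections on each of two halves, and an automorphism exchanging the halves creates a nontrivial identity. The second is the use of independent labels on tuples of every length, together with an ultrafilter, as in~\cite{BPP}. We take one pair of halves for each nonzero vector of an infinite vector space. Every pair is then exchanged by some automorphism, while any finitely many polymorphisms leave some pair in place.

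\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Let $\Lambda$ be a countably infinite vector space over $\Z_2$, and let $\lambda_1,\lambda_2,\dots$ enumerate its nonzero vectors. Consider sets in which every injective tuple of positive length is labeled by two elements of $\Z_2$, its \emph{side} and its \emph{value}, without any constraints. The finite labeled sets form an amalgamation class with finitely many isomorphism types of each size. Its Fra\"{\i}ss\'e limit $\B$ is homogeneous and $\omega$-categorical, and it embeds every countable labeled set. Let $A$ be its domain.

\step{1} Let $\clo$ consist of the operations $f\colon A^m\to A$ for which there exist
\begin{itemize}
\item coefficients $c_1,\dots,c_m\in\Z_2$ with sum $1$,
\item a linear map $\chi_f\colon\Lambda\to\Z_2$, and
\item maps $\iota_{f,n}\colon\Z_2^m\to\{1,\dots,m\}$ for $n\geq1$,
\end{itemize}
with the following property. Whenever $\tup a_1,\dots,\tup a_m$ are injective $n$-tuples with sides $\sigma=(\sigma_1,\dots,\sigma_m)$, the tuple $f(\tup a_1,\dots,\tup a_m)$ is injective, its side is $\sum_ic_i\sigma_i+\chi_f(\lambda_n)$, and its value is that of $\tup a_{\iota_{f,n}(\sigma)}$.

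The set $\clo$ contains the projections and is closed under composition. Each of $c_i$, $\chi_f(\lambda_n)$ and $\iota_{f,n}$ can be read off from the values of $f$ on a fixed finite set. These data are therefore unique, and they stabilize along convergent sequences, so $\clo$ is closed. Hence $\clo=\Pol(\A)$, where $\A$ carries all relations preserved by $\clo$. As $\clo$ contains $\Aut(\B)$, the structure $\A$ is $\omega$-categorical.

Given a linear map $\chi\colon\Lambda\to\Z_2$, add $\chi(\lambda_n)$ to the side of every injective $n$-tuple of $\B$, for all $n$. The result is homogeneous with the same finite substructures, and is thus isomorphic to $\B$. An isomorphism is an element $\alpha_\chi\in\Aut(\A)$ whose associated linear map is $\chi$. For unary $f\in\clo$, the map $\alpha_{\chi_f}^{-1}f$ is a self-embedding of $\B$, so it agrees on each finite set with an automorphism. Therefore $\A$ is a core.

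\step{2} Finitely many linear maps $\Lambda\to\Z_2$ have a common nonzero vector in their kernels. So there is an ultrafilter $\mathcal U$ on the positive integers that contains $\{n:\chi(\lambda_n)=0\}$ for every linear $\chi$. For $f\in\clo$, let $\xi(f)$ be the projection onto the coordinate $i$ with $\{n:\iota_{f,n}(0,\dots,0)=i\}\in\mathcal U$.

If $\chi_f(\lambda_n)=0$, then $f$ preserves the set of injective $n$-tuples of side $0$, and acts on their values as the projection onto the coordinate $\iota_{f,n}(0,\dots,0)$. Given finitely many operations $f$, it follows that for $\mathcal U$-almost all $n$, each of them preserves this set and acts on the values as $\xi(f)$. Hence $\xi$ preserves composition and projections, and is a clone homomorphism $\clo\to\Proj$.

\step{3} Suppose that $\xi'\colon\clo\to\Proj$ is a continuous clone homomorphism. By \cite[Corollary~6.1]{BP}, we may take it to be uniformly continuous. So there is a finite nonempty $F\subseteq A$ such that ternary operations agreeing on $F^3$ have the same image. Let $N=|F|^3$. For $1\leq n\leq N$, choose a linear $\chi$ with $\chi(\lambda_n)=1$, and let $\alpha_n=\alpha_\chi$.

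We label the set $A^{3+N}$. An injective $n$-tuple over it is a sequence $\tup a_1,\dots,\tup a_{3+N}$ of $n$-tuples over $A$. If one of these is not injective, assign side $0$ and value $0$. Otherwise, let $\sigma_i$ be the side of $\tup a_i$, and assign the side $\sigma_1+\sigma_2+\sigma_3$. Assign the value of $\tup a_1$ if $\sigma_4=\dots=\sigma_{3+N}=\sigma_1$, and the value of $\tup a_3$ if not. Let $t$ embed this labeled set into $\B$. Then $t\in\clo$, and the operations
\[
u(x,y,z)=t(x,y,z,x,\dots,x),\qquad u'(x,y,z)=t(y,z,x,\alpha_1(y),\dots,\alpha_N(y))
\]
are injective.

Consider an injective $n$-tuple over $F^3$, given by $n$-tuples $\tup x,\tup y,\tup z$. Necessarily $n\leq N$. If one of $\tup x,\tup y,\tup z$ is not injective, then the images under $u$ and $u'$ both have side $0$ and value $0$. Otherwise, the side of both images is the sum of the sides of $\tup x,\tup y,\tup z$. Both also have the value of $\tup x$; for $u'$ this holds because $\alpha_n(\tup y)$ and $\tup y$ have different sides. By homogeneity, $\gamma u$ and $u'$ agree on $F^3$ for some $\gamma\in\Aut(\B)$.

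Thus $\xi'(\gamma u)=\xi'(u')$. Since $\xi'$ sends unary operations to the identity, the projection $\xi'(t)$ satisfies
\[
\xi'(t)(x,y,z,x,\dots,x)\approx\xi'(t)(y,z,x,y,\dots,y).
\]
The two argument lists differ in every position, so this is impossible.
\end{proof}

\section{Conclusion}\label{sect:conclusion}

A single pseudoloop identity characterizes the conjectured borderline for $\omega$-categorical cores exactly when it does so for finite cores. The tractability conjecture itself remains open, but the $4$-ary identity can now be assumed in any attempt at it.

Three questions seem natural. The first is whether the hypothesis on the group can be dropped from Corollary~\ref{cor:quotient}; by its proof, what remains is the case of a component that maps onto a directed cycle rotated by the group. The second is to classify the systems of several identities, like the one in Theorem~\ref{thm:main}(iv), that characterize the borderline. The third is whether Theorem~\ref{thm:cont} can be witnessed by a reduct of a finitely bounded homogeneous structure. Our example uses labels on tuples of unbounded length, and by~\cite{KP} no example has a homogeneous Ramsey expansion in a finite relational language.

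\end{document}
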